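# Higher Fano manifolds: proof of the logarithmic and toric conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Fano manifold, not a projective space, whose Chern characters $\mathrm{ch}_1,\dots,\mathrm{ch}_k$ are positive. We prove that $\dim X\ge 2^k-1$, with equality only for the quadric, and that $X$ is covered by rational $k$-folds. We also prove that projective spaces are the only smooth projective toric varieties with positive $\mathrm{ch}_2$.

## 1. Introduction

We work over $\mathbb C$. A class of codimension $j$ is *positive* (resp. *nef*) if it has positive (resp. nonnegative) degree on every $j$-dimensional subvariety. A Fano manifold is *$k$-Fano* if $\mathrm{ch}_j$ is positive for all $j\le k$. We write $p_j=j!\,\mathrm{ch}_j$, an integral class. The quadric has $p_j(Q^n)=(n+2-2^j)h^j$, so $Q^{2^k-1}$ is $k$-Fano.

We settle three problems arising from the work of de Jong–Starr [dJS] and Araujo–Castravet [AC1].

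* **Characterizing $\mathbb P^n$.** Araujo and Castravet asked whether every $n$-Fano $n$-fold is $\mathbb P^n$. It was later conjectured that $\lceil\log_2(n+2)\rceil$-Fano suffices ([A+1, Conjecture 1.7], in the form of [Su2, Conjecture 1.1]). This was known for manifolds of index at least $n-2$ and for homogeneous spaces of Picard number one [AC2, A+1].
* **The toric conjecture.** Projective spaces should be the only toric 2-Fano manifolds. This was known up to dimension 8 [SSS], and for extreme values of the minimal projective bundle dimension [A+2].
* **Rational subvarieties.** A $k$-Fano manifold should be covered by rational $k$-folds [A+1]. This was known under extra hypotheses: for $k=2$ [dJS], for $k=3$ [AC1], and for general $k$ [Su1, Na, Su2].

**Theorem A.** *Let $k\ge2$, and let $X$ be a $k$-Fano manifold of dimension $n$ that is not a projective space.*

1. *Every free rational curve on $X$ has anticanonical degree at least $2^k-1$.*
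2. *We have $n\ge 2^k-1$, with equality only if $X\cong Q^n$.*
3. *A general point of $X$ lies on a rational $k$-fold. For $k\ge3$ it lies on the image of a generically injective morphism $\mathbb P^k\to X$.*

*In particular, a $\lceil\log_2(n+2)\rceil$-Fano $n$-fold is $\mathbb P^n$.*

An *immersion* means an unramified morphism.

**Theorem B.** *Let $X$ be a rationally connected projective manifold, and let $\mathbb P^m\to X$, $m\geq1$, be an immersion with trivial normal bundle. If $\mathrm{ch}_2(X)$ is nef, this $\mathbb P^m$ is a fibre of a smooth $\mathbb P^m$-fibration of $X$. If $\mathrm{ch}_2(X)$ is positive, then $X\cong\mathbb P^m$.*

**Corollary C.** *A smooth projective toric variety with positive $\mathrm{ch}_2$ is a projective space.*

Indeed, its fan has a primitive relation $x_0+\dots+x_m=0$ [Ba, Proposition 3.2], so it contains an open set $\mathbb P^m\times(\mathbb C^*)^{n-m}$. No Fano hypothesis is needed.

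We use the minimal family $H$ of rational curves through a general point. When $H$ is a projective space, the Chern character formula of [AC1] gives no obstruction. Sections 3 and 4 treat this case by moving the point. Section 5 proves a numerical form of Hartshorne's complete intersection conjecture for Fano manifolds of high index. This produces the bound $2^k-1$ in Section 6.

## 2. Preliminaries

Let $X$ be a Fano $n$-fold, and let $d+2$ be the least anticanonical degree of a free rational curve. Let $H$ be a component of the space of such curves through a general point $x$. It is smooth and projective of dimension $d$. The following facts are known.

**(F1)** The tangent map $\tau:H\to\mathbb P^{n-1}$ is finite and birational onto its image (Kebekus, Hwang–Mok; see [AC1, 2.2]). Put $L=\tau^*\mathcal O(1)$. The map $\tau$ is immersive at a curve exactly when the curve is *standard*, that is, $T_X$ pulls back to $\mathcal O(2)\oplus\mathcal O(1)^d\oplus\mathcal O^{n-d-1}$ [Ar, Proposition 2.7].

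**(F2)** The operator $T=\pi_*\mathrm{ev}^*$ of the universal family preserves positivity, and
$$\mathrm{ch}(H)+1+e^L=\frac{L}{1-e^{-L}}\,T(\mathrm{ch}X)$$
[AC1, 1.1, 2.7]. In particular $T(p_2X)=-2K_H-dL$.

**(F3)** If $X$ is 2-Fano, then $-2K_H-dL$ is ample. If $X$ is 3-Fano and $H\not\cong\mathbb P^d$, then $\rho(H)=1$, the class $\mathrm{ch}_2(H)$ is positive on all nonzero pseudoeffective 2-cycles, and minimal rational curves on $H$ have $L$-degree one [AC1, 1.2 and its proof, 4.5].

**(F4)** Let $(Z,h)$ be a polarized $r$-fold with $-2K_Z-rh$ ample. By [AC1, 4.3], one of the following holds:

* $(Z,h)$ is $(\mathbb P^r,\mathcal O(2))$ or $(\mathbb P^1,\mathcal O(3))$;
* $\mathrm{Pic}\,Z=\mathbb Zh$ and $Z$ contains a line;
* $\rho(Z)=2$ and $Z$ contains a line of anticanonical degree $\lfloor r/2\rfloor+1$. If $r$ is even, then $(Z,h)=(\mathbb P^{r/2}\times\mathbb P^{r/2},\mathcal O(1,1))$.

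**(F5)** A copy of $(\mathbb P^j,\mathcal O(1))$ in $(H,L)$ gives a finite morphism $\mathbb P^{j+1}\to X$ that sends the lines through one point to the corresponding curves. It is generically injective if this $\mathbb P^j$ avoids the finite set of curves singular at $x$ [AC1, 2.1, 2.3].

For a bundle $V$ on a polarized variety and a polynomial $g$, let $g[V]$ be the sum of $g$ over the Chern roots of $V$. We make such expressions homogeneous by inserting powers of the polarization. Put $\nabla g(t)=g(t)-g(t-1)$. Then (F2) reads
$$T(p_jX)=L^{j-1}+(\nabla t^j)[T_H\oplus\mathcal O].\tag{2.1}$$

Suppose the minimal curves of a polarized Fano $r$-fold $(Z,h)$ have degree one, and the tangent map embeds their family $Z'$ in $\mathbb P^{r-1}$ with normal bundle $N'$. Write $h$ also for the hyperplane class of $Z'$. Then $T(h)=1$, and $T(\gamma h)=T(\gamma)h$ for $\gamma$ of positive degree [AC1, 2.2]. So (2.1) and the Euler sequence give
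$$T\big(g[T_Z\oplus\mathcal O]\big)=(r+1)g(1)-(\nabla g)[N'].\tag{2.2}$$
If $Z$ itself is embedded by $h$ in codimension $c$ with normal bundle $N$, put $E=N(-1)$ and $E'=N'(-1)$. Then
$$T\big(g[E]\big)=c\,g(0)+(\nabla g)[E'].\tag{2.3}$$

**Lemma 2.1.** *Let $\rho:S\to B$ be a $\mathbb P^1$-bundle over a smooth projective curve. Let $\mathcal Q$ be a torsion-free sheaf on $S$ that is trivial on a general fibre. Then $\mathrm{ch}_2(\mathcal Q)=-\operatorname{length}R^1\rho_*\mathcal Q(-1)\le0$.*

*Proof.* We have $\rho_*\mathcal Q(-1)=0$. As $c_1(\mathcal Q)$ is numerically a multiple of a fibre, Riemann–Roch gives $\chi(\mathcal Q(-1))=\mathrm{ch}_2(\mathcal Q)$. ∎

## 3. Proof of Theorem B

An immersion of $\mathbb P^m$ is birational onto its image. Indeed, it is étale over the normalization of the image, and $\chi(\mathcal O_{\mathbb P^m})=1$.

Let $n=\dim X$. Let $B$ be a smooth projective curve with function field $K$, and let $f:\mathbb P^m_K\to X_K$ be an immersion with trivial normal bundle. Let $Y$ be the normalization of the closure of its image in $X\times B$. It has maps $f:Y\to X$ and $\pi:Y\to B$, and we write $F$ for the class of a fibre. After a finite base change there is a resolution $Y'\to Y$, an isomorphism over $K$, whose fibres over $B$ are reduced with simple normal crossings.

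Fix an ample line bundle $A$ on $X$ and an isomorphism $f^*A\cong\mathcal O(a)$ over $K$. Then $\xi=f^*A/a$ is $\pi$-ample. The $a$-th power of
$$\sum_i(-1)^iv_i\,dv_0\wedge\dots\wedge\widehat{dv_i}\wedge\dots\wedge dv_m$$
is a rational section of $\omega_{Y'/B}^a\otimes f^*A^{m+1}$. Write its divisor as $a\Delta$. Then $\Delta$ is vertical and
$$\Delta\sim_{\mathbb Q}K_{Y'/B}+(m+1)\xi .$$
Let $\lambda_b$ be the least coefficient in $\Delta$ of a component of $Y'_b$. Put $\Lambda=\sum\lambda_b\,b$ and $\lambda=\deg\Lambda$.

**Proposition 3.1.** *Every irreducible surface $S\subset Y$ dominating $B$ satisfies*
$$f^*\mathrm{ch}_2(X)\cdot S\ \le\ \frac{m+1}{2}\,\xi^2\cdot S-\lambda\,\xi\cdot F\cdot S .$$

*Proof.* As in Mori's work, we use Frobenius to make the leading term of Riemann–Roch dominate.

*Step 1: reductions.* Both sides scale by the degree under generically finite covers. By the covering trick and semistable reduction, we may replace $S$ by a smooth surface $g:S\to Y$ with two properties:

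* in the Stein factorization $S\xrightarrow{\rho}B'\xrightarrow{\beta}B$, the map $\rho$ is semistable and has a section $o$;
* the bundle $g^*\mathcal O(1)$ on the generic fibre $C$ of $\rho$ extends to a line bundle $M$ with $M^a=(fg)^*A$.

Reduce all the data to a finite field of large characteristic $p\nmid a$, and work over its algebraic closure. Let $q$ run through the powers of the order of that field. Let $\phi$ denote the $q$-Frobenius endomorphisms of $S$ and $B'$.

Let $\hat X\to X$ be the $\mathbb G_m$-torsor of trivializations of $A$. The bundle $\hat T=T_{\hat X}/\mathbb G_m$ is an extension of $T_X$ by $\mathcal O_X$. On $\mathbb P^m_K$ there is an exact sequence
$$0\to\mathcal O(1)^{m+1}\to f^*\hat T\to\mathcal O^{n-m}\to0.\tag{3.1}$$
Put
$$\mathcal E=(fg\phi)^*\hat T(-o),\qquad \mathcal T=\rho_*\mathcal E,\qquad \mathcal W=\rho_*M^q(-o),\qquad w=\operatorname{rk}\mathcal W.$$
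By (3.1), $\mathcal T$ and $\mathcal W^{\oplus(m+1)}$ have the same generic fibre. Let $t_b$ be the length of the torsion of $R^1\rho_*\mathcal E$ at $b\in B'$.

*Step 2: a space of maps.* Let $\mathcal H\to B'$ parametrize pairs consisting of a map $u:S_b\to X$ and an isomorphism $u^*A\cong M^{aq}|_{S_b}$. We require the pair to agree at $o(b)$ with the one given by $fg\phi$. That given pair defines a section $s$ of $\mathcal H$.

First-order deformations give
$$\mathcal Hom(s^*\Omega_{\mathcal H/B'},\mathcal G)=\rho_*(\mathcal E\otimes\rho^*\mathcal G),$$
functorially in the coherent sheaf $\mathcal G$. Locally, represent $R\rho_*\mathcal E$ by a map between two free modules. Then $s^*\Omega_{\mathcal H/B'}$ is the cokernel of the transposed map. So its dual is $\mathcal T$, and its torsion has length $t_b$ at $b$.

Let $\mathbb A$ be the affine space of $(m+1)$-tuples in $H^0(C,M^q)$ that agree at $o$ with the tuple defining $g\phi$. The open set of tuples without common zeros maps to the generic fibre of $\mathcal H$. This map is a monomorphism, because $\mathbb A^{m+1}_K\setminus0\to\hat X_K$ is unramified and $C$ is geometrically connected. It is bijective on tangent spaces at $s$, and its source is smooth. Hence it is an open immersion near $s$. Let $\mathcal Z\subset\mathcal H$ be the closure of its image.

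*Step 3: a local inequality.* Fix $b\in B'$ with uniformizer $t$, and let $\nu_b$ be the coefficient of $b$ in $(\beta\phi)^*\Lambda$. A local basis of $\mathcal W$ gives a translation-invariant volume form $\eta$ on $\mathbb A$. We claim that
$$\Omega=t^{-\lfloor w\nu_b\rfloor}\,dt\wedge\eta$$
is regular in codimension one on the normalization of $\mathcal Z$, over a neighbourhood of $b$.

The fibre $S_b$ is reduced, and $\mathcal W|_b$ injects into $H^0(S_b,M^q(-o))$. So étale locally there are sections $x_1,\dots,x_w$ of $\rho$, disjoint from $o$, such that $\mathcal W\cong\bigoplus x_j^*M^q$. Trivialize the bundles $x_j^*M$. Evaluation at $x_j$ defines morphisms $e_j:\mathcal Z\to\hat X$, and also affine maps $\mathbb A\to\mathbb A^{m+1}$. Up to a unit, $\eta$ is the wedge product of the pullbacks of $dv_0\wedge\dots\wedge dv_m$ under these affine maps.

Put $\hat Y=Y'\times_X\hat X$. The form $(dv_0\wedge\dots\wedge dv_m)^a$ descends to a rational section of $\omega^a_{\hat Y/B}$. Its divisor is the pullback of $a\Delta$, and $\Delta\ge\pi^*\Lambda$. Since $\hat Y\to\hat X$ is proper, each $e_j$ lifts to $\hat Y$ at every codimension one point of the normalization of $\mathcal Z$.

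Locally, $\omega_{\hat Y/B}$ is generated by a wedge product of regular 1-forms and forms $dz/z$, where $z$ defines a component of a singular fibre. At a horizontal divisor of the normalization, no form $dz/z$ occurs. At a divisor over $b$, the wedge product of $dt/t$ with the pullbacks of these generators has at most a simple pole. So their wedge product with $dt$ is regular. The inequality $\Delta\ge\pi^*\Lambda$ supplies a factor $t^{a\nu_b}$ in $\eta^a$ for each $j$. Thus $\Omega^a$ is regular, which proves the claim.

Embed $\mathcal H$ near $s(b)$ in $P=\mathbb A^N\times B'$, and let $c$ be the codimension of $\mathcal Z$. By Step 2 and elementary divisors, there are equations $G_1,\dots,G_c$ of $\mathcal H$ and relative coordinates $z_i$ such that, as relative differentials along $s$,
$$dG_i=t^{\epsilon_i}dz_i,\qquad\sum\epsilon_i=t_b.$$
By duality, $\Omega$ is a section of the dualizing sheaf $\omega_{\mathcal Z}$. Let $I$ be the ideal of $\mathcal Z$. The adjunction map $\omega_{\mathcal Z}\otimes\wedge^c(I/I^2)\to\omega_P|_{\mathcal Z}$ (see [EM, §9]) shows that $\Omega\wedge dG_1\wedge\dots\wedge dG_c$ is a regular section of $\omega_P|_{\mathcal Z}$. Restricting to $s$ gives
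$$\operatorname{ord}_b(\eta|_s)+t_b\ge\lfloor w\nu_b\rfloor,$$
where $\eta|_s$ is viewed as a rational section of $\det\mathcal T^\vee$.

The number of $b$ with $\nu_b\neq0$ is independent of $q$. Also $w=q\deg M|_C+O(1)$ and $\sum\nu_b=q\lambda\deg\beta$. Summing over $b$ gives
$$\deg\mathcal T-\sum t_b\le(m+1)\deg\mathcal W-q^2\lambda\,\xi\cdot F\cdot S+O(q).\tag{3.2}$$

*Step 4: Riemann–Roch.* As $M$ is nef, $h^1(S,M^q(-o))=O(q)$. Hence $\deg\mathcal W=\frac12q^2\xi^2\cdot S+O(q)$. By Riemann–Roch and relative duality,
$$\deg\mathcal T-\sum t_b=q^2f^*\mathrm{ch}_2(X)\cdot S-\deg\rho_*(\mathcal E^\vee\otimes\omega_\rho)+O(q).$$

Let $\mathcal N\subset(fg)^*\hat T^\vee$ be the saturated subsheaf extending the trivial subbundle given by (3.1). Embed it in $\rho^*\mathcal O(D)^{n-m}$ for a fixed divisor $D$ on $B'$. For large $q$,
$$\rho_*(\mathcal E^\vee\otimes\omega_\rho)=\rho_*(\phi^*\mathcal N\otimes\omega_\rho(o))\subset\big(\phi^*\mathcal O(D)\otimes\rho_*\omega_\rho(o)\big)^{n-m},$$
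and both sides have the same rank. So the degree of this sheaf is at most $O(q)$. Divide (3.2) by $q^2$ and let $q\to\infty$. ∎

The next lemma is a form of Zhang's inequality on successive minima [Zh].

**Lemma 3.2.** *Let $V$ be a projective variety of dimension $j+1\ge2$ dominating $B$. Let $\zeta$ be a relatively ample $\mathbb Q$-divisor with $\zeta^{j+1}<0$. Then $\zeta^2\cdot S<0$ for some surface $S$ dominating $B$.*

*Proof.* Suppose $j\geq2$. Take a rational number $t$ slightly less than $\zeta^{j+1}/((j+1)\zeta^jF)$. Then $(\zeta-tF)^{j+1}>0$, so a multiple of $\zeta-tF$ is effective by Riemann–Roch on $B$. Also $\zeta^j(\zeta-tF)<0$. Vertical divisors have positive $\zeta^j$-degree, so some horizontal component has negative degree. Apply induction to that component. ∎

**Proposition 3.3.** *If $\mathrm{ch}_2(X)$ is nef, then $Y\to B$ is a projective bundle, and every fibre is immersed in $X$ with trivial normal bundle.*

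*Proof.* Apply Proposition 3.1 and Lemma 3.2 to $\xi-\frac{\lambda}{m+1}F$. They show that $\xi^{m+1}\ge\lambda$. We next use a jet estimate in the spirit of [Fu].

*Step 1: jets.* In each fibre of $Y'$, choose a component whose coefficient in $\Delta$ is $\lambda_b$. By weak approximation on $\mathbb P^m_K$, some section $\sigma$ of $Y'\to B$ meets all the chosen components. It lies in the smooth locus of $Y'\to B$, and $(K_{Y'/B}+(m+1)\xi)\cdot\sigma=\lambda$.

For $l$ divisible by $a$, the jet map
$$\pi_*\mathcal O(l\xi)\to\pi_*\big(\mathcal O(l\xi)/I_\sigma^{l+1}\big)$$
is an isomorphism over $K$. Filtering the target by powers of $I_\sigma$ shows that its degree is $\lambda l^{m+1}/(m+1)!+O(l^m)$. The source has degree $\xi^{m+1}l^{m+1}/(m+1)!+O(l^m)$. Hence the cokernel has length $O(l^m)$.

Let $z=\sigma(b)$. We claim that $\xi\cdot\Gamma\ge\operatorname{mult}_z\Gamma$ for every irreducible curve $\Gamma\subset Y'_b$ through $z$. Suppose not. Blow up $\sigma$, with exceptional divisor $P$, and let $\hat\Gamma$ be the strict transform of $\Gamma$. For a small $\epsilon>0$,
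$$(l\xi-jP)\cdot\hat\Gamma\le-\epsilon l\qquad\text{whenever }(1-\epsilon)l\le j\le l .$$
Take a nonzero section of $l\xi-jP$ near the fibre, of multiplicity $\mu$ along $\hat\Gamma$. Its leading term is a nonzero section of $\mathrm{Sym}^\mu\Omega^1\otimes\mathcal O(l\xi-jP)$ on the normalization of $\hat\Gamma$. Thus $\mu\ge\epsilon'l$ for a fixed small $\epsilon'>0$.

So the restrictions of all such sections to the $m$-fold $P$ vanish to order at least $\epsilon'l$ at a fixed point of $\hat\Gamma\cap P$. The $j$-th graded piece of the jet map therefore has cokernel of length at least $\epsilon''l^m$, for a fixed $\epsilon''>0$. Summing over $j$ contradicts the bound $O(l^m)$.

*Step 2: the fibres.* By the claim, the chosen component $D\subset Y'_b$ has $\xi^m\cdot D\ge1$, and $Y'\to Y$ is an isomorphism near $z$. Since $\xi^m\cdot Y_b'=1$, all other components are contracted in $Y$. As $D$ was any component with coefficient $\lambda_b$, the others have larger coefficients.

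Pushing forward $\Delta-\lambda_bY'_b$ shows that $-K_Y\sim_{\mathbb Q}(m+1)\xi$ near $Y_b$. The coefficients of $\Delta-\lambda_bY'_b$ are the log discrepancies of $(Y,Y_b)$, so this pair is plt. Hence $Y_b$ is a klt Fano variety, and the Seshadri constant of $-K_{Y_b}$ at the smooth point $z$ is at least $m+1$. A klt Fano $m$-fold for which this constant exceeds $m$ is $\mathbb P^m$ [LZ, Theorem 2]. So $Y\to B$ is a projective bundle.

*Step 3: the normal bundles.* Let $N$ be the cokernel of $T_{Y/B}\to f^*T_X$. The degeneracy locus $R$ of this map lies in finitely many fibres. It contains no fibre, because $f$ is finite on fibres.

Put $\zeta=-K_{Y/B}/(m+1)$, so that $\zeta^{m+1}=0$. As $N$ is trivial on a general fibre, $\mathrm{ch}_2(N)=-j\zeta F$ for some rational number $j$. Therefore
$$f^*\mathrm{ch}_2(X)=\tfrac{m+1}{2}\big(\zeta-\tfrac{j}{m+1}F\big)^2,$$
and Lemma 3.2 gives $j\le0$.

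Any line $\ell\not\subset R$ in a fibre extends to a $\mathbb P^1$-subbundle $S$ meeting $R$ in a finite set. Then $N|_S$ is torsion-free, so Lemma 2.1 gives $j=0$ and $H^1(N|_\ell(-1))=0$. As $N|_\ell$ has degree zero, it is locally free and trivial. Every point lies on such a line, so $R$ is empty. Finally, a bundle on $\mathbb P^m$ that is trivial on all lines through one point is trivial [OSS, I.3.2.1]. ∎

*Proof of Theorem B.* Immersions with trivial normal bundle form a smooth open subset of $\mathrm{Hom}(\mathbb P^m,X)$. The group $\mathrm{PGL}_{m+1}$ acts freely on it, since every automorphism of $\mathbb P^m$ has a fixed point. Let $Z$ be the connected component of the quotient algebraic space that contains the given immersion. Its universal family $\mathcal P\to Z$ is étale over $X$.

The space $Z$ is separated, because a family over a smooth curve is the normalization of its image. It is proper by Proposition 3.3. As $X$ is simply connected, $\mathcal P\cong X$.

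Suppose $\dim Z>0$. Pull the fibration back along a nonconstant map $\mathbb P^1\to Z$. The result is the bundle of lines in a split vector bundle $V$. Let $W$ be the sum of two summands of largest degree. The corresponding surface is finite over $X$, and on it $\mathrm{ch}_2(X)$ has degree $\deg V-\frac{m+1}2\deg W\le0$. So $\mathrm{ch}_2(X)$ is not positive. ∎

**Corollary 3.4.** *If $X$ is 2-Fano and $(H,L)\cong(\mathbb P^d,\mathcal O(1))$ with $d\ge0$, then $X\cong\mathbb P^{d+1}$.*

*Proof.* Here $\tau$ is an embedding, so all curves of $H$ are standard. Consider the map $\mathbb P^{d+1}\to X$ of (F5). It is immersive at the distinguished point, where its differential induces $\tau$. Along each line through that point, the differential therefore embeds $\mathcal O(2)\oplus\mathcal O(1)^d$ in the positive part of $T_X$. Comparing degrees shows that this embedding is an isomorphism. So the map is an immersion whose normal bundle is trivial on these lines, and hence trivial. Apply Theorem B. ∎

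## 4. The Veronese and twisted cubic cases

**Proposition 4.1.** *Let $X$ be 2-Fano with $(H,L)\cong(\mathbb P^d,\mathcal O(e))$, where either $e=2$ and $d\geq1$, or $(d,e)=(1,3)$. Then $\mathrm{ch}_3(X)$ is not nef.*

*Proof.* We construct a complete two-parameter family of minimal curves and compute $\mathrm{ch}_3$ on it.

*Step 1: a surface of curves.* Let $\ell\cong\mathbb P^1\to X$ be a general curve in the dominating family of $H$. It is standard. Let $U\to\ell$ be the pullback, under evaluation, of the coarse space of one-pointed genus zero stable maps of the same class. It has a section $\sigma(y)=(\ell,y)$. Along $\sigma$ the map $U\to\ell$ is smooth, with relative tangent spaces $H^0(N_\ell(-y))$. These form the bundle $\mathcal O(-1)^d$. For general $y$, the component $H_y$ of $U_y$ through $\sigma(y)$ is $\mathbb P^d$.

Let $\psi$ be the cotangent class at the marked point, and let $\theta=\pi_*\mathrm{ev}^*p_2(X)$. On a line in $H_y$ they have degrees $e$ and $4-e$, by (F2). The class $\theta$ is nef.

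The class $\psi$ is nef on each $U_y$. To see this, take a one-parameter family. If the marked component is generically not contracted, the first nonzero derivative at the marked point gives a section of a power of $\psi$. Otherwise use the nefness of $\psi$ for stable pointed curves.

The tangent map $\tau$ is immersive on $U_y$ at $\sigma(y)$ for every $y$. Its second fundamental forms there give a map of trivial bundles on $\ell$,
$$\mathrm{II}:\mathrm{Sym}^2(\mathcal O(-1)^d)\otimes\mathcal O(2)\to\mathcal O^{n-d-1}.$$
This is Mok's parallel transport [Mo]. The map is nonzero, since $\tau(H)$ is not linear by (F1). Choose a summand $\mathcal O(-1)$ on whose square $\mathrm{II}$ is nonzero, and hence nowhere zero.

For general $y$, take the line in $H_y$ through $\sigma(y)$ in that direction. Let $\Pi'\to\ell$ be the normalization of the closure of the surface swept out by these lines. The section $\sigma$ lifts to $\Pi'$.

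*Step 2: the surface is immersed along $\sigma$.* Fix any $y_0$. Let $B\subset U_{y_0}$ be the image of a component of $\Pi'_{y_0}$ through $\sigma(y_0)$. It is a rational curve, and its general point is a birational map. So $\theta\cdot B\ge1$.

If $e=2$, we claim that $\psi\cdot B>1$. We have $\psi\cdot B\ge\deg\tau|_B\ge1$. Suppose equality holds. Then all maps in the family are immersive at the marked point, so their automorphisms act trivially on the marked component. Contracting the other components gives a ruled surface over the normalization of $B$. Its marked section has square $-1$ and maps to a point of $X$.

Contracting that section gives a map $\mathbb P^2\dashrightarrow X$ with two-dimensional image, regular along a line that maps to $\ell$. The pencil of lines through a general point $y$ of this line gives a curve in $H_y$ of $\tau$-degree at most one. This is impossible, as $L=\mathcal O(2)$. The claim follows.

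Now use $\theta$ if $e=3$, and $\psi$ if $e=2$. Their nefness shows that only one component of $\Pi'_{y_0}$ passes through $\sigma(y_0)$, that it has multiplicity one, and that it is birational to $B$. The curve $B$ is smooth at $\sigma(y_0)$. This is clear if $d=1$. If $e=2$, it holds because $\tau$ is locally an embedding and $\tau(B)$ has degree at most two.

Thus $\Pi'\to\ell$ is smooth, and $\Pi'\to U$ is immersive, along $\sigma$. Resolve $\Pi'$ and contract the fibre components that miss $\sigma$. This gives a ruled surface $\Pi\to\ell$ with $\sigma^2=-1$. So $\Pi$ is the blow-up of $\mathbb P^2$ at a point $o$. Let $h$ be the class of a line.

Let $Z\subset\Pi$ be the set where $\Pi\dashrightarrow U$ is undefined or does not give a free birational map from $\mathbb P^1$. It is closed, and it misses both $\sigma$ and a general fibre. So it is finite.

The unpointed family is constant along $\sigma$, so it descends to $\mathbb P^2\setminus Z$. It has a rational section, so it is the projectivization of a rank two bundle. This bundle extends to a vector bundle $W$ on $\mathbb P^2$. Let $\pi:\mathcal C\to\Pi$ be the pullback of $\mathbb P(W)$. Let $s$ be the marked section, so far defined over $\Pi\setminus Z$. Extend the line bundle $\psi$ from $\Pi\setminus Z$ to $\Pi$. It has degree $e$ on fibres and $-2$ on $\sigma$, so
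$$\psi=(e-2)h+2\sigma,\qquad\psi^2\le-3.\tag{4.1}$$

*Step 3: the map $\mathcal C\dashrightarrow X$ is a morphism, and $s$ extends to a section.*

Suppose $e=3$. Let $\hat{\mathcal C}$ be the normalization of the closure of the image of the family in $\mathbb P^2\times X$. Suppose its fibre over $z\in Z$ contains a surface. Then the preimage of the line $\overline{oz}$ has two components mapping onto surfaces in $X$. But its total $p_2$-degree is one, a contradiction.

So $\hat{\mathcal C}$ and $\mathbb P(W)$ are isomorphic in codimension one. An ample divisor on $X$ induces a relatively ample divisor on both, so they are isomorphic. The closure of $s$ contains no fibre of $\pi$, since such a fibre would be contracted in $X$. Hence $s$ extends.

Suppose $e=2$. By our choice of direction, $\tau(B)$ is not a line. So $\tau$ maps every fibre of $\Pi$ onto a smooth conic. Hence the derivative $\psi^{-1}\to T_X|_\ell$ at the marked point extends over $Z$ without zeros.

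Near $z\in Z$, choose a local function $u$ on $X$ whose differential is nonzero in the direction $\tau(z)$. Each nearby curve has a unique Möbius coordinate $v$ with $u-u(y)=v+O(v^3)$ at the marked point. This trivializes the pointed family on a punctured neighbourhood of $z$, so $s$ extends. The Taylor coefficients in $v$ of the map to $X$ extend across $z$ by Hartogs' theorem. So $\mathcal C\dashrightarrow X$ is regular along $s$, and its indeterminacy locus is finite.

The section $s$ maps $\sigma$ isomorphically onto the fibre of $\mathbb P(W)$ over $o$. By (4.1), after a twist it gives a sequence
$$0\to\mathcal O\to W\to I_o\to0.$$
As $\mathrm{Ext}^1(I_o,\mathcal O)=\mathbb C$, the pair $(W,s)$ is the same as in the case $X=Q^3$. In that case the family consists of the lines meeting a given line. So $\mathbb P(W)$ is the blow-up of $Q^3$ along a line $\ell_0$, with exceptional divisor $s$.

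We obtain $\varphi:Q^3\dashrightarrow X$, regular near $\ell_0$ and outside a finite set. It is immersive along $\ell_0$, because its differential carries the conic of directions of lines onto a smooth conic. A hyperplane section avoiding the finite set has $p_2(X)$-degree $4-e=2$.

Suppose $\varphi$ is undefined at a point $w$. The normalized graph has an exceptional divisor over $w$, which is finite over $X$. The tangent hyperplane section at $w$ is singular there, so its pullback contains this divisor with multiplicity at least two. Its strict transform is not contracted, since it meets $\ell_0$. The total $p_2$-degree is then at least three, a contradiction.

*Step 4: the computation.* Let $N=\mathrm{ev}^*T_X/T_\pi$ and $G=\pi_*N(-s)$. The sheaf $N$ is flat over $\Pi$, and $R^1\pi_*N(-s)$ is supported on $Z$. The sheaf $G$ is locally free. Off $Z$ it is the pullback of the relative tangent bundle of $U\to\ell$ [AC1, (2.2)].

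Since $T_{\Pi/\ell}=h+\sigma$, there is an exact sequence
$$0\to\mathcal O(h)\to G(-\sigma)\to\mathcal Q\to0.$$
Here $\mathcal Q$ is torsion-free of rank $d-1$, and trivial on $\sigma$ and on a general fibre. So $c_1(\mathcal Q)=0$, and $\mathrm{ch}_2(\mathcal Q)\le0$ by Lemma 2.1.

Put $t=c_1(T_\pi)=2s+\psi$, so that $t^2=\psi^2$. Grothendieck–Riemann–Roch gives
$$\mathrm{ch}\big(R\pi_*N(-s)\big)e^{-\psi/2}=\pi_*\big(\mathrm{ch}(N)(1-t^2/24)\big).$$
By (4.1), the degree two part of the left side is at most $1/2$ if $e=2$, and at most $1/8$ if $e=3$. Therefore
$$\int_{\mathcal C}\mathrm{ev}^*\mathrm{ch}_3(X)\le\frac12+\frac{d+8}{24}\psi^2\le\frac12-\frac98<0.\qquad∎$$

## 5. Numerical splitting of normal bundles

We use four classical results on a smooth nondegenerate $r$-fold $Z\subset\mathbb P^{r+c}$; see [La, Chapter 3] and [Za].

* (Barth) $H^i(\mathbb P^{r+c},\mathbb C)\cong H^i(Z,\mathbb C)$ for $i\le r-c$.
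* (Fulton–Hansen) If $\dim\operatorname{Tan}Z<2r$, then $\operatorname{Tan}Z=\operatorname{Sec}Z$.
* (Zak) If $\operatorname{Sec}Z\ne\mathbb P^{r+c}$, then $\dim\operatorname{Sec}Z\ge\frac32r+1$.
* (Zak) A hyperplane is tangent to $Z$ along a set of dimension at most $c-1$.

We also use Hwang's nondegeneracy theorem [Hw, Theorem 2.5 and its proof].

**(H)** If the variety of minimal rational tangents of a Fano $r$-fold of Picard number one is smooth of dimension at least $(r-1)/2$, then it is irreducible and nondegenerate in $\mathbb P^{r-1}$.

The use of secant varieties in part (a) below follows [HK, IR].

**Proposition 5.1.** *Let $Z\subset\mathbb P^{r+c}$ be a smooth nondegenerate $r$-fold with $\mathrm{Pic}\,Z=\mathbb Zh$ and $-K_Z=(r+1-m)h$, where $m\ge1$. Put $E=N_Z(-1)$, so that $c_1(E)=mh$.*

*(a) If $r\ge4m-3$, then $c\le2m-1$.*

*(b) If $r\ge4m-1$, then $c\le m$, and $c(E)=\prod_{i=1}^c(1+u_ih)$ in $H^*(Z,\mathbb C)$ for some integers $u_i\ge0$.*

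The bound in (b) is sharp: $G(2,5)$ and the spinor tenfold have $r=4m-2$ and $c>m$.

*Proof.* If $m=1$, then $Z$ is a quadric. So assume $m\ge2$, which gives $r\ge2m+1$. Then $Z$ is covered by lines. By (H), the lines through a general point $z$ form a smooth irreducible nondegenerate variety $Z'\subset\mathbb P^{r-1}$. It has codimension $m$ and dimension $r'=r-1-m$.

(a) As $r>3m-3$, Zak's bound gives $\operatorname{Sec}Z'=\mathbb P^{r-1}$. So a general $v\in T_zZ$ is a sum $v_1+v_2$ with $[v_i]\in Z'$.

The second fundamental form $\mathrm{II}$ of $Z$ vanishes on $Z'$. So $\mathrm{II}(v_i,\cdot)$ kills the affine tangent space of $Z'$ at $v_i$, and has rank at most $m$. The images of both maps contain $\mathrm{II}(v_1,v_2)=\frac12\mathrm{II}(v,v)\neq0$. Hence
$$\dim\operatorname{Tan}Z=r+\operatorname{rk}\mathrm{II}(v,\cdot)\le r+2m-1<2r,$$
and $\operatorname{Sec}Z=\operatorname{Tan}Z$. If $c\ge2m$, Zak's bound gives $r\le4m-4$, a contradiction.

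(b) Suppose $c>m$. On each line $\ell$ through $z$, the bundle $E$ is globally generated of degree $m$. So $h^0(E^\vee|_\ell)\ge c-m$. Its nonzero sections define hyperplanes tangent to $Z$ along $\ell$.

The hyperplanes tangent at $z$ form a $\mathbb P^{c-1}$. So one of them is tangent along a family of lines through $z$ of dimension at least $r'-m$. These lines sweep out a cone of dimension at least $r-2m$. Zak's tangency theorem and (a) give $r-2m\le c-1\le2m-2$, a contradiction. Thus $c\le m$.

Now $r-c\ge2c$ and $r'-m\ge2m-2$. By Barth's theorem, all Chern classes of $E$ and of $E'=N_{Z'}(-1)$ are multiples of powers of $h$. For the top Chern class of $N_{Z'}$ we use the self-intersection formula instead. So we may write
$$c(E)=\prod_{i=1}^c(1+u_ih),\qquad c(E')=\prod_{l=1}^m(1+v_lh),\qquad u_i,v_l\in\mathbb C.$$
By (2.3),
$$\sum_iu_i^j=\sum_l\big(v_l^j-(v_l-1)^j\big)\qquad\text{for }1\le j\le r'+1.$$
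Since $r'+1\ge2m\ge c+m$, Newton's identities give an equality of multisets
$$\{u_i\}\sqcup\{v_l-1\}=\{0,\dots,0\}\sqcup\{v_l\},$$
with $c$ zeros on the right. Reducing modulo $\mathbb Z$ shows that every $u_i$ is an integer. There are at least as many negative integers among the $v_l-1$ as among the $v_l$. So no $u_i$ is negative. ∎

## 6. Proof of Theorem A

### The bound on degrees

We must show that $d+2\ge2^k-1$. Corollary 3.4 gives $d\ge1$, which settles $k=2$.

Let $k\ge3$. By (F3), Corollary 3.4 and Proposition 4.1, $H$ is not a projective space. So $H$ is 2-Fano, has Picard number one, and is covered by curves of $L$-degree one. Let $Y$ be a minimal family on $H$. Put $r=\dim Y$ and $c=d-1-r$.

The map $\tau$ is an embedding near a general point of $H$, and it maps curves of $L$-degree one to lines. Hence such curves through that point are determined by their tangent directions. Their normal bundles inject into sums of copies of $\mathcal O(1)$, so they are standard. Thus the tangent map embeds $Y$ in $\mathbb P^{d-1}$ with codimension $c$. By Corollary 3.4 applied to $H$, the variety $Y$ is not linear. In particular $r\ge1$.

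Put $E=N_Y(-1)$ and
$$\delta_j(u)=(u+1)^j-2u^j+(u-1)^j.$$
By (2.1) and (2.2),
$$A_j:=T\,T(p_jX)=(d+2)h^{j-2}-\delta_j[E].\tag{6.1}$$
These classes are positive for $2\le j\le\min(k,r+2)$. Explicitly,
$$A_2=2r+4-d,\qquad A_3=(d+2)h-6c_1(E),\qquad A_4=A_2h^2-12p_2(E).$$

From $A_2\ge1$ we get $d+2\le2r+5$. Since $c_1(E)=K_Y+(r+1)h$, the class $-6K_Y-(4r+1)h$ is positive. By (F4), either $\mathrm{Pic}\,Y=\mathbb Zh$, or $Y$ is a conic, $\mathbb P^1\times\mathbb P^1$ or $\mathbb P^2\times\mathbb P^2$. In every case $c_1(E)=mh$ for an integer $m\ge1$, and
$$6m+1\le d+2\le2r+5.\tag{6.2}$$
This settles $k=3$.

If $d=5$, then $H$ is a 2-Fano fivefold of index $r+2\ge3$. By the classification [AC2, Theorem 1.3], it is $Q^5$ or the five-dimensional $G_2/P_2$. In the second case $Y$ is a twisted cubic, which was just excluded. Hence
$$d=5\ \Longrightarrow\ (H,L)\cong(Q^5,\mathcal O(1)).\tag{6.3}$$
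In particular $r\ge2$ always, since $r=1$ would force $d=5$.

Now let $k\ge4$.

**Claim.** *We have $c(E)=\prod(1+u_ih)$ for integers $u_i\ge0$.*

If $m=1$, then $Y$ is a quadric in its linear span, and the claim is clear. If $r\ge4m-1$, apply Proposition 5.1(b) in the linear span. By (6.2), it remains to exclude
$$m\ge2,\qquad r=3m-2+s,\qquad0\le s\le m.$$
In this range $A_2\le2s+1$, so
$$(2s+1)h^2-12p_2(E)\ \text{ is positive.}\tag{6.4}$$

Suppose $m=2$. Then $Y$ is a del Pezzo manifold of dimension at least four. Noether's formula on a surface section gives $p_2(E)h^{r-2}=24-4\deg Y$. So (6.4) forces $\deg Y\ge6$. By Fujita's classification (see [AC2, §2]), $Y=\mathbb P^2\times\mathbb P^2$, and $s=0$. On a product of two lines, $p_2(E)$ and $h^2$ both have degree two. This contradicts (6.4).

Suppose $m\ge3$. Then $r\ge2m+1$. By (H), the variety $Y'\subset\mathbb P^{r-1}$ of lines through a general point of $Y$ is smooth, irreducible and nondegenerate. It has codimension $m$ and dimension $r'=2m-3+s$. By (2.3) and (6.4),
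$$(12m+2s+1)h-24c_1(E')\ \text{ is positive.}$$
Thus $-K_{Y'}-th$ is positive, where
$$t=\frac{r'}2+1+\frac{m-3}2+\frac{10s-1}{24}\ \ge\ \Big\lfloor\frac{r'}2\Big\rfloor+1 .$$
(For $(m,s)=(3,0)$, the inequality uses that $r'=3$ is odd.) By (F4), $\mathrm{Pic}\,Y'=\mathbb Zh$. So $c_1(E')=m'h$ for an integer $m'\ge1$ with $12m'\le6m+s$. Consequently
$$r'\ge4m'-3+2s/3.$$
Proposition 5.1(a) applied to $Y'$ gives $m\le2m'-1$, and hence $s\ge6$. Then Proposition 5.1(b) applies and gives $m\le m'$. So $s\ge6m$, contradicting $s\le m$. The claim is proved.

By the claim and (6.1),
$$d+2\ge1+\sum_i\delta_j(u_i)\qquad\text{for }2\le j\le\min(k,r+2).\tag{6.5}$$
The polynomial $\delta_j$ has nonnegative coefficients, and $\delta_j(1)=2^j-2$. Since $\sum u_i=m\ge1$, we obtain $d+2\ge2^j-1$. The value $j=r+2$ would give $2^{r+2}-1\le2r+5$, which is false for $r\ge2$. So we may take $j=k$. This proves (1).

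### The bound on dimension

If $d=n-1$, then $\tau$ is an isomorphism onto $\mathbb P^{n-1}$, contrary to Corollary 3.4. So $n\ge d+2\ge2^k-1$.

Suppose $n=2^k-1$. For $k=2$, the only 2-Fano threefolds are $\mathbb P^3$ and $Q^3$ [AC2, Theorem 1.2]. (The effective cone of a Fano threefold is rational polyhedral, so the notion of positivity used there agrees with ours.)

Let $k\ge3$. We claim that $(H,L)\cong(Q^{n-2},\mathcal O(1))$. For $k=3$ this is (6.3). For $k\ge4$, (6.5) gives $m=1$. Then $A_4>0$ gives $A_2\ge13$, so $r\ge(d-1)/2$. By (H) applied to $H$, the quadric $Y$ spans $\mathbb P^{d-1}$. So $c=1$, and $H$ has index $r+2=d$. By Kobayashi–Ochiai, $H$ is a quadric.

Being birational, $\tau$ is given by the complete system $|L|$. So it is an embedding, and all curves of $H$ are standard. The universal family contracts to the quadric cone $\Sigma\subset\mathbb P^n$ over $H$. The map $\Sigma\to X$ is an immersion. At the vertex this follows from the description of $\tau$, and elsewhere from standardness. By adjunction its normal bundle is $\mathcal O(1)$.

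Let $\mathfrak V$ be the formal neighbourhood of this immersion. Since $H^1(\Sigma,\mathcal O(i))=0$ for all $i$,
$$h^0(\mathcal O_{\mathfrak V}(\Sigma))=n+2,\qquad h^0(\mathcal O_{\mathfrak V}(2\Sigma))=\tbinom{n+3}2-1.$$
Hence $\mathfrak V$ maps into a quadric $Q\subset\mathbb P^{n+1}$ having $\Sigma$ as a hyperplane section. The map is an isomorphism on $\Sigma$ and on its conormal bundle. So it identifies $\mathfrak V$ with the completion of $Q$ along $\Sigma$.

In particular $Q$ is smooth along $\Sigma$. A singular point elsewhere would make $Q$ a cone over $\Sigma$, and hence singular at the vertex of $\Sigma$. So $Q$ is smooth. Formal rational functions along a hyperplane section are rational [HM]. We therefore get $\varphi:Q\dashrightarrow X$, regular and étale near $\Sigma$, and hence outside a finite set.

As $2k\le n$, the quadric $Q$ is covered by linear spaces $\mathbb P^k$. A general one has $p_k(X)$-degree $n+2-2^k=1$. Suppose $\varphi$ is undefined at a point $w$, and specialize a general $\mathbb P^k$ to one through $w$. The limit of the image cycles contains the strict image, which has dimension $k$. The linear system defining $\varphi$ has an isolated base point on this $\mathbb P^k$, so the strict image has smaller degree than the limit cycle. Hence the limit is a sum of two nonzero effective $k$-cycles, and its $p_k$-degree is at least two. This is a contradiction.

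So $\varphi$ is a morphism. It is étale by purity, and an isomorphism because $X$ is simply connected. This proves (2).

### Rational subvarieties

For $k=2$, the manifold $H$ is Fano of positive dimension. A rational curve in $H$ sweeps out a rational surface through $x$.

For $k\ge3$, we first show that $Y$ contains a linear $\mathbb P^{k-2}$. For $k=3$ this follows from (F4) and the list of possibilities for $Y$, as $r\geq2$.

Let $k\ge4$. Put $Y_0=Y$, and let $Y_{j+1}$ be a component of the variety of lines through a general point of $Y_j$, as long as $Y_j$ is covered by lines. By (2.3), passing from $Y_j$ to $Y_{j+1}$ replaces each Chern root $uh$ of the twisted normal bundle by $h,2h,\dots,uh$. Put $w=\sum u_i^{k-2}\ge1$ and $r_j=\dim Y_j$. For $j\le k-3$ we have
$$-K_{Y_j}=(r_j+1-m_j)h,\qquad m_j=\sum_i\binom{u_i+j}{j+1}\le w,\qquad r_{j+1}=r_j-1-m_j .$$
Since $\delta_k(u)\ge k(k-1)u^{k-2}$, the inequalities (6.2) and (6.5) give $r\ge\binom k2w-2$. Therefore
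$$r_j\ge\tbinom k2w-2-(k-3)(w+1)\ge2w\ge2m_j\qquad(j\le k-3).$$
So $Y_j$ has index greater than $(r_j+1)/2$ and is covered by lines. Hence $Y_{k-2}$ is nonempty. Taking successive cones gives a linear $\mathbb P^{k-2}\subset Y$.

By (F5) and the global generation of $L$, a general point of $H$ lies on a copy of $(\mathbb P^{k-1},\mathcal O(1))$. Suppose all these copies met the finite set of curves singular at $x$. Then the lines through one point would cover $H$. A general such line would be very free, of anticanonical degree at least $d+1$. But that degree is $r+2\le d$.

So some copy avoids the finite set, and (F5) gives a generically injective morphism $\mathbb P^k\to X$ through $x$. This proves (3). ∎
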